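\documentclass[a4paper,11pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,dsfont}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\1}{\mathds 1}\newcommand{\eps}{\varepsilon}\newcommand{\ao}{\mathfrak a}
\newcommand{\cN}{\mathcal N}\newcommand{\cK}{\mathcal K}\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\sfs}{\mathsf s}\newcommand{\sfc}{\mathsf c}\newcommand{\sfG}{\mathsf G}
\newcommand{\sfR}{\mathsf R}\newcommand{\sfV}{\mathsf V}
\newcommand{\tU}{\tilde U}\newcommand{\tg}{\tilde g}
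\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nrm}[1]{|\!|\!|#1|\!|\!|}

\title{Self-Bound Quantum Droplets in a Dilute Bose Mixture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two species of bosons on $\Z^3$ with on-site interactions. The scattering length is $\ao>0$ within each species and $-(1+\delta)\ao$ between them. Petrov predicted that, for small $\delta>0$, the Lee--Huang--Yang energy stops the mean-field collapse and produces self-bound droplets of a very dilute liquid. For every fixed, sufficiently small $\ao$, we prove that binding sets in exactly at $\delta=0$, and that as $\delta\downarrow0$ the ground state energy is given by Petrov's extended Gross--Pitaevskii functional, uniformly in the number of particles. We also derive the equation of state of the liquid.
\end{abstract}

\section{Introduction}

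\subsection{Setting and main result}

Two species of bosons, labelled by $\sigma\in\{1,2\}$, hop on $\Z^3$ and interact when they share a site. Writing $|X|^2=X^*X$, their Hamiltonian on the Fock space over $\ell^2(\Z^3;\C^2)$ is
\begin{equation}\label{H}
H=\sum_{\langle x,y\rangle,\sigma}|a_{x\sigma}-a_{y\sigma}|^2+\frac12\sum_{x,\sigma,\tau}U_{\sigma\tau}|a_{x\sigma}a_{x\tau}|^2 ,
\end{equation}
where each nearest-neighbor bond is counted once. The dispersion is $\omega(p)=2\sum_j(1-\cos p_j)$. The scattering length between species $\sigma$ and $\tau$ equals $g_{\sigma\tau}/8\pi$, with
\[
g_{\sigma\tau}=\frac{U_{\sigma\tau}}{1+GU_{\sigma\tau}},\qquad G=\int_{[-\pi,\pi]^3}\frac{1}{2\omega(p)}\frac{dp}{(2\pi)^3}\ge\frac1{12}.
\]
We choose the couplings so that
\begin{equation}\label{g}
g_{11}=g_{22}=g=8\pi\ao>0,\qquad g_{12}=g_{21}=-(1+\delta)g .
\end{equation}
Let $n_x$ be the number of particles at $x$, and $\cN=\sum_xn_x$. We denote by $E(N)$ the infimum of $H$ on the sector $\cN=N$. There is no trap, so $E$ is subadditive, non-positive and non-increasing, and $E(N)<0$ means that the particles bind. We denote by $f(\rho)$ the thermodynamic ground state energy per site at total density $\rho$, defined using states supported in large cubes. By the usual subadditivity argument \cite{Ru}, $f$ exists and is convex, $f(0)=0$, and $H\ge|\Omega|f(\cN/|\Omega|)$ on states supported in a cube $\Omega$.

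If both species have density $\rho/2$, the mean-field energy density is $-2\pi\ao\delta\rho^2$, which predicts collapse for $\delta>0$. Petrov \cite{Pe} observed that the Lee--Huang--Yang correction \cite{LHY}, computed for mixtures by Larsen \cite{La}, is positive and does not vanish with $\delta$. The two terms balance at $\rho=\delta^2\varrho$, where their sum is $\delta^5e(\varrho)$ with
\begin{equation}\label{e}
e(\varrho)=-2\pi\ao\varrho^2+\frac{512\sqrt\pi}{15}(\ao\varrho)^{5/2}=-\frac g4\varrho^2+\frac{2\sqrt2}{15\pi^2}(g\varrho)^{5/2}.
\end{equation}
The energy per particle $e(\varrho)/\varrho$ is minimal at
\[
\varrho_0=\frac{25\pi}{16384\,\ao^3},\qquad\text{where}\qquad \frac{e(\varrho_0)}{\varrho_0}=-\frac{25\pi^2}{24576\,\ao^2}.
\]
Petrov predicted that $N=m\delta^{-5/2}$ particles form a droplet of size $\delta^{-3/2}$, described by
\begin{equation}\label{eGP}
\cE(m)=\inf\Big\{\int_{\R^3}|\nabla u|^2+e(u^2)\ :\ u\in H^1(\R^3;\R),\ \int u^2=m\Big\}.
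\end{equation}
Such droplets were later observed in potassium mixtures \cite{Ca,Se}. By scaling, $\cE(m)/m$ is the infimum of $m^{-2/3}\|\nabla u\|_2^2+\int e(u^2)$ over $\|u\|_2=1$. Hence it is continuous, non-positive and non-increasing, and tends to $e(\varrho_0)/\varrho_0$ as $m\to\infty$. Since $e(\varrho)\ge-C\varrho^{5/3}$, the Gagliardo--Nirenberg inequality gives a critical mass $m_c>0$ with $\cE(m)<0$ if and only if $m>m_c$.

For a single repulsive species, the leading order of the energy was proved in \cite{Dy,LY}. The Lee--Huang--Yang term was obtained in \cite{YY,BCS,BBCOS} as an upper bound and in \cite{FS} as a lower bound; see \cite{HHNST,HHST} for positive temperature and \cite{MNW} for the leading order on lattices. Potentials with a negative part were treated to leading order in \cite{Le,Yi}, and repulsive mixtures in \cite{MNO,Ol}. All these systems are gases, in which a positive term of order $\rho^2$ dominates the energy. The closest result for a self-bound system is the derivation of Dyson's formula for the two-component charged Bose gas \cite{LS,So}. That is a high-density limit, and there the Bogoliubov energy is the source of binding. To our knowledge, Petrov's liquid has not been derived from a many-body Hamiltonian before, in the continuum or on a lattice.

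\begin{theorem}[Droplets]\label{thm1}
There is $g_0>0$ such that the following holds for every fixed $0<g\le g_0$. If $\delta=0$, then $E(N)=0$ for all $N$. Moreover,
\begin{equation}\label{main}
\lim_{\delta\downarrow0}\ \sup_{N\ge1}\ \frac{\big|E(N)-\delta^{1/2}\cE(\delta^{5/2}N)\big|}{\delta^3N}=0 .
\end{equation}
\end{theorem}

\begin{theorem}[Equation of state]\label{thm2}
For every fixed $0<g\le g_0$ and $\varrho>0$,
\[
\lim_{\delta\downarrow0}\delta^{-5}f(\delta^2\varrho)=e^{**}(\varrho):=\begin{cases}\varrho\,e(\varrho_0)/\varrho_0,&\varrho\le\varrho_0,\\ e(\varrho),&\varrho\ge\varrho_0.\end{cases}
\]
\end{theorem}

In particular, no cluster of any size is bound at $\delta=0$, whereas for $m>m_c$ and small $\delta>0$ a cluster of $m\delta^{-5/2}$ particles is bound. The function $e^{**}$ is the convex envelope of $e$. Its linear part describes a liquid of density $\delta^2\varrho_0$ coexisting with the vacuum.

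The coupling $g$ is small but does not tend to zero. Truncating the Born series for the scattering lengths at any order would cause an error of order $\rho^2=\delta^4$, larger than all terms in \eqref{e}. We do not treat large $g$, the case $g_{11}\ne g_{22}$, or the continuum.

\subsection{Reduction to small boxes and to a trial state}

Throughout, $\eps>0$ is a small absolute constant. For a box $B\subset\Z^3$, let $H_B$ be the Neumann Hamiltonian, which keeps the terms of \eqref{H} that lie inside $B$.

Let $0<\eta<1$. Fix $\chi\in C_c^\infty((0,1)^3)$ with $0\le\chi\le1$ and $\int\chi\ge1-\eta$. For $y\in\R^3$ and $\ell=\lceil\delta^{-1-\eps}\rceil$, put $B_y=\Z^3\cap(\delta^{-3/2}y+[0,\ell)^3)$ and
\begin{equation}\label{rho}
\varrho(y)=\frac1{\delta^2\ell^3}\sum_{x\in B_y}n_x,\qquad
\tilde\varrho(y)=\frac1{\delta^2\ell^3}\sum_x\chi\Big(\frac{x-\delta^{-3/2}y}{\ell}\Big)n_x .
\end{equation}
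These are commuting multiplication operators. For $Y\in\R^3$ and $\varrho\ge0$, set
\[
\Phi_R(Y,\varrho)=\sup_{X\in\R^3,\,|X|\le R}\big(X\cdot Y-|X|^2\varrho\big).
\]
This is a truncation of $|Y|^2/4\varrho$.

\begin{proposition}[Lower bound in a small box]\label{plow}
Let $g\le g_0$, $R\ge1$ and $0<\eta<1$. For all sufficiently small $\delta>0$ and all $y$, with $\varrho,\tilde\varrho$ evaluated at $y$,
\[
\delta^{-5}\ell^{-3}H_{B_y}\ge\min\{e(\varrho),R\varrho\}-\eta\varrho+(1-\eta)\1_{\{\varrho\ge\eta\}}\Phi_R(\nabla\tilde\varrho,\varrho).
\]
\end{proposition}

\begin{proposition}[Trial state]\label{pup}
Let $g\le g_0$, let $u\in C_c^\infty(\R^3;\R)$ and $\eta>0$. For all sufficiently small $\delta>0$ there is a normalized Fock space vector, with all particles in $\delta^{-3/2}\operatorname{supp}u$, in which
\[
\av{H}\le\delta^{1/2}\Big(\int\big[|\nabla u|^2+e(u^2)\big]+\eta\Big),\qquad \Big\langle\Big|\delta^{5/2}\cN-\int u^2\Big|\Big\rangle\le\eta .
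\]
\end{proposition}

The next lemma involves no quantum mechanics. It is proved in Appendix \ref{appB}.

\begin{lemma}\label{lcl}
There is $C=C(g)$ with the following property. Let $R\ge C$, $\eta\le1/C$, and $0\le\tilde\varrho\le\varrho$ with $\tilde\varrho\in C_c^\infty(\R^3)$, $\int\varrho=m$ and $\int\tilde\varrho\ge(1-\eta)m$. Then
\[
\int\Big[(1-\eta)\1_{\{\varrho\ge\eta\}}\Phi_R(\nabla\tilde\varrho,\varrho)+\min\{e(\varrho),0\}\Big]\ge\cE(m)-C(R^{-1}+R^2\eta^{1/4})m .
\]
\end{lemma}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

The statement about $\delta=0$ is part of Proposition \ref{pstab} below. Let $\delta>0$. Each site belongs to $B_y$ for a set of $y$ of measure $\delta^{9/2}\ell^3$, and each bond for a smaller set. Therefore
\begin{equation}\label{slide}
\delta^{-1/2}H\ge\delta^{-5}\ell^{-3}\int H_{B_y}\,dy .
\end{equation}
For every configuration of $N$ particles, the functions \eqref{rho} satisfy the assumptions of Lemma \ref{lcl} with $m=\delta^{5/2}N$. Insert Proposition \ref{plow} in \eqref{slide}, and choose first $R$ large and then $\eta$ small. This gives the lower bound in \eqref{main}, uniformly in $N$. In particular, $E(n)\ge-C\delta^3n$ for all $n$.

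For the upper bound it suffices to consider sequences with $\delta\to0$ and $\delta^{5/2}N\to m\in[0,\infty]$. If $m=0$, use $E\le0$. If $0<m<\infty$, take $u\in C_c^\infty$ with $\int u^2<m$ and energy close to $\cE(m)$. In the state of Proposition \ref{pup}, monotonicity of $E$ gives
\[
\av H\ge E(N)-C\delta^3\av{\cN\1_{\{\cN>N\}}}\ge E(N)-C_u\eta\,\delta^{1/2},
\]
which proves the claim. If $m=\infty$, use $E(N)\le\lfloor N/N'\rfloor E(N')$ with $N'=\lceil m'\delta^{-5/2}\rceil$, and let $m'\to\infty$ after $\delta\to0$. This proves Theorem \ref{thm1}.

For Theorem \ref{thm2}, let $t\mapsto\mu t-\mathsf p$ be the tangent to $e^{**}$ at $\varrho$. Then $\mathsf p\ge0$, and $\min\{e(t),Rt\}\ge\mu t-\mathsf p$ for $R\ge\mu$. Use this in \eqref{slide} for the boxes that meet a large cube; all other boxes are empty. We obtain $f(\delta^2\varrho)\ge\delta^5(e^{**}(\varrho)-\eta\varrho)$ for small $\delta$.

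Conversely, let $\varrho'>\max\{\varrho,\varrho_0\}$. Let $u$ be supported in a large cube, with $u^2=\varrho'$ outside a boundary layer of unit width. The state of Proposition \ref{pup} lives in a cube $\Omega$ and has $\av\cN/|\Omega|>\delta^2\varrho$. By Jensen's inequality and the monotonicity of $f(\rho)/\rho$, we have $f(\delta^2\varrho)\le\delta^2\varrho\,\av H/\av\cN$. Letting $\delta$ and $\eta$ tend to zero and then enlarging the cube gives $\limsup\delta^{-5}f(\delta^2\varrho)\le\varrho\,e(\varrho')/\varrho'$. Finally let $\varrho'\downarrow\max\{\varrho,\varrho_0\}$. \qed

\subsection{Strategy of the proofs of Propositions \ref{plow} and \ref{pup}}

Lower bounds for repulsive gases use $V\ge0$ to obtain condensation in small boxes, to exclude overcrowded boxes, and to discard the quartic interaction between excited particles. None of these steps is available here. At $\delta=0$, dense clusters are excluded only by the Lee--Huang--Yang energy itself, at every length scale.

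We therefore argue by induction on the side length $\ell$ of the box. The bound at smaller scales gives a rough bound at scale $\ell$, which penalizes excitations and high densities. It also shows that $j$ excited particles are stable with a margin of about $j^{-2/3}$. This is enough to run Bogoliubov theory at scale $\ell$, and the positivity of its correction term closes the induction.

The cubic terms must be renormalized, because the soft pairs of \cite{YY} contribute at the order of \eqref{e}. Here we borrow an exclusion cutoff from Haberberger, Hainzl, Schlein and Triay \cite{HHST}, which builds on cutoffs from \cite{BCS}. They avoid the commutator expansion of a cubic generator. Instead, an exclusion rule forbids the creation of a pair of high momenta when one is already present. The pair-creating operator then squares to zero, exponentials have a closed form, and the full transformation is a product of such explicit factors.

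In \cite{HHST} this serves an upper bound at positive temperature. We use the cutoff in a lower bound, in its simplest form, with one pair in total (Lemma \ref{lcub}). It confines the cubic renormalization to the sector with two fast particles, where the attractive problem can be solved exactly by completing the square. In all other sectors we need only the small stability margin. In the trial state, the cubic transformation is again a product of explicit unitaries. Its factors are conditional displacements of Lang--Firsov type \cite{LF}.

We also use the $c$-number substitution \cite{LSY}, localization in the number of excitations \cite{LNSS}, and a scattering equation in the box, as in \cite{HST}. The idea of keeping the kinetic energy of low momenta comes from \cite{LS}. Overlapping boxes were used to recover a gap in \cite{CLN,Ju}.

\medskip
\emph{Organization of the paper.} Section \ref{s2} contains the induction and the proof of Proposition \ref{plow}. Both rest on Proposition \ref{pbox}, which is proved in Section \ref{s3}. Section \ref{s4} constructs the trial state. The appendices treat scattering in a box and Lemma \ref{lcl}.

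\section{Stability at the threshold}\label{s2}

\subsection{Notation and statements}

An \emph{$\ell$-box}, for an integer $\ell\ge1$, is a product $B$ of three intervals of $\Z$ with cardinalities $\ell_j\in[\ell,4\ell]$. Its Neumann Laplacian $D$ has eigenvalues $\omega_p=\omega(p)$, with $p_j\in\frac{\pi}{\ell_j}\{0,\dots,\ell_j-1\}$. The normalized eigenfunctions are real and bounded by $(8/|B|)^{1/2}$. For $p\ne0$ we have $\omega_p\ge1/(4\ell^2)$, and at most $C\ell^3E^{3/2}$ nonzero modes have $\omega_p\le E$. It follows that
\begin{equation}\label{sob}
\|f\|_\infty^2\le C\min\{E,1\}^{1/2}\av{f,Df}
\end{equation}
for $f$ in the span of these modes, and that
\begin{equation}\label{heat}
0\le e^{-\theta D}(x,x)-|B|^{-1}\le C\theta^{-3/2}.
\end{equation}

On the Fock space over $B$, let $\cK=d\Gamma(D)$, and let $\cN_+$ count the particles in nonzero modes. Let $H_B^0$ denote $H_B$ at $\delta=0$. We put $\nu=\ell/g$ and
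\[
\cW=g\sum_xn_x(n_x-1)=g\sum_{x,\sigma,\tau}|a_{x\sigma}a_{x\tau}|^2,\qquad
\cP=\frac1{100}\Big(\frac{\cN_+}{\ell^{2+\eps}}+\frac g\ell\cW+\frac g{\ell^3}\cN\Big).
\]

\begin{proposition}[Stability]\label{pstab}
There is $g_0>0$ such that, for $g\le g_0$, every $\ell\ge1$ and every $\ell$-box $B$,
\begin{equation}
H_B^0\ge\cP-\nu^\eps\ell^{-2}\min\{1,\cN/\nu\}.\tag{$S_\ell$}
\end{equation}
Consequently, $H\ge0$ on $\Z^3$ when $\delta=0$.
\end{proposition}

The Bogoliubov energy density is
\[
I(\lambda)=\int_{[-\pi,\pi]^3}\beta(\omega(p),\lambda)\frac{dp}{(2\pi)^3},\qquad
\beta(\omega,\lambda)=\frac12\Big(\sqrt{\omega^2+2\lambda\omega}-\omega-\lambda\Big)+\frac{\lambda^2}{4\omega}.
\]
The function $\beta$ is decreasing in $\omega$, increasing and convex in $\lambda$, and comparable to $\min\{\lambda^2/\omega,\lambda^3/\omega^2\}$. Hence $I$ is increasing and convex. By scaling and dominated convergence,
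\begin{equation}\label{I}
I(\lambda)\asymp\min\{\lambda^{5/2},\lambda^2\},\qquad \lim_{\lambda\downarrow0}\lambda^{-5/2}I(\lambda)=\frac{2\sqrt2}{15\pi^2}.
\end{equation}
We shall use the parameters
\[
\Lambda=\nu^{0.22},\qquad M_0=\nu^{0.405},\qquad M=\nu^{0.41},
\]
and, for $J\ge2$, the truncated kinetic energy
\[
\cT_J=(1-J^{-1})\,d\Gamma(\min\{D,J\ell^{-2}\})\ge\cN_+/(8\ell^2).
\]

\begin{proposition}[Boxes with few excitations]\label{pbox}
Let $g$ be below an absolute constant. Let $J\ge2$, $\ell\ge2$, $\nu\ge\nu_0(J)$ and $0\le\delta\le\nu^{-1+2\eps}$. Assume $(S_r)$ for all $r<\ell$. Then, for every $\ell$-box, on the subspace $\{\cN=n\le\nu^{1+6\eps},\ \cN_+\le M_0\}$, and with $k=n/\nu$,
\[
H_B-\nu^{-1}\cW\ge\cT_J-\frac{g\delta n^2}{4|B|}+|B|\,I\Big(\frac{gn}{|B|}\Big)-C_J\ell^{-2}(k+k^2\log\ell).
\]
The constants $\nu_0(J)$ and $C_J$ do not depend on $g$ or $\ell$.
\end{proposition}

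We write $X\lessapprox Y$ if $X\le\nu^{C\eps}Y$ for large $\nu$, with a numerical constant $C$ independent of $\eps$. Finitely many such bounds occur, and $\eps$ is chosen small in terms of their constants. Up to Section \ref{s24}, and in Section \ref{s3} and Appendix \ref{appA}, all constants are independent of $g$ and $\ell$.

\subsection{Two localization lemmas}

\begin{lemma}[Subdivision]\label{lsub}
Let $r\le\ell$, assume $(S_r)$, and let $B$ be an $\ell$-box. Let $\mathcal Z_r$ count the particles that have another particle within sup-distance $4r$, and put $\cK_r=d\Gamma(\min\{D,r^{-2}\})$. Then
\begin{align}
H_B^0&\ge c\,r^{-\eps}\cK_r+\frac{g}{100r}\cW+\frac g{100r^3}\cN-64\nu^\eps\ell^3r^{-5},\label{suba}\\
H_B^0&\ge c\,r^{-\eps}\cK_r+\frac{g}{100r}\cW-\nu^\eps gr^{-3}\mathcal Z_r .\label{subb}
\end{align}
\end{lemma}

\begin{proof}
Cut each side of $B$ into consecutive cells with between $r$ and $2r$ points. Merge the cells in pairs $(1,2),(3,4),\dots$ or in pairs $(2,3),(4,5),\dots$, leaving unpaired cells alone. Taking products gives eight partitions of $B$ into $r$-boxes. For each of them, drop the bonds between different sub-boxes and apply $(S_r)$. There are at most $64\ell^3/r^3$ sub-boxes. In a sub-box with at most one particle, the kinetic gap alone gives $r^{-2}\cN_+/4$, with no error; we use this for \eqref{subb}.

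Now average over the partitions, and let $P$ be the average of the eight projections onto piecewise constant functions. It remains to show that $1-P\ge c\min\{r^2D,1\}$. Since $P=P_1\otimes P_2\otimes P_3$ with $0\le P_j\le1$, it suffices to work in one dimension. The case of a single cell is trivial. Otherwise, $2\av{f,(1-P_j)f}$ dominates the sum, over all pairs of adjacent cells, of the squared distance of $f$ from its mean on the pair. This sum is at least $c(\|f-\tilde f\|^2+r^2\|\nabla\tilde f\|^2)$, where $\tilde f$ interpolates the cell averages linearly. The last expression is at least $\frac c2\av{f,\min\{r^2D,1\}f}$.
\end{proof}

Let $\zeta_1,\zeta_2\ge0$ be fixed smooth functions of $\cN_+/M_0$ with $\zeta_1^2+\zeta_2^2=1$, such that $\zeta_1=1$ for $\cN_+\le M_0/2$ and $\zeta_1=0$ for $\cN_+\ge M_0$.

\begin{lemma}[Localization in $\cN_+$]\label{lims}
Let $0\le\delta\le1$, and let $X=H_B-\cP$ or $X=H_B-2\cP$. For large $\nu$, on the sector $\cN=n\le\nu^{1+6\eps}$,
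\[
X+\cP\ge\zeta_1X\zeta_1+\zeta_2X\zeta_2 .
\]
\end{lemma}

\begin{proof}
Let $\psi_j$ be the component of $\psi$ with $\cN_+=j$. The localization error is
\[
\frac12\sum_{i,j,j'}(\zeta_i(j)-\zeta_i(j'))^2\av{\psi_j,X\psi_{j'}} .
\]
Only the interaction contributes, and only when $|j-j'|\le2$ and $j,j'\ge M_0/4$. Write $a_{x\sigma}a_{x\tau}=A^{(0)}+A^{(1)}+A^{(2)}$, according to the number of factors in nonzero modes. The product $A^{(0)*}A^{(1)}$ vanishes after summation over $x$. Moreover,
\[
g\sum\big(|A^{(0)}|^2+|A^{(1)}|^2\big)\le Cgn^2\ell^{-3},\qquad \cW_+:=g\sum|A^{(2)}|^2\le2\cW+Cgn^2\ell^{-3}\lessapprox\nu\cP .
\]
Since $\cW_+$ commutes with $\cN_+$, Cauchy--Schwarz bounds the error by
\[
CM_0^{-2}\big(gn^2\ell^{-3}\av{\1_{\{\cN_+\ge M_0/4\}}}\big)^{1/2}\av{\cW_+}^{1/2}\lessapprox\nu M_0^{-5/2}\av\cP=\nu^{-1/80}\av\cP .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{pstab}}

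We choose a large number $L$, then $\ell_0\ge L$, and finally $g_0$. Since $\nu\ge1/g_0$, we may assume throughout that $\nu$ is as large as needed. We work on a sector $\cN=n\ge1$.

Let $\ell\le\ell_0$. At $\delta=0$, we have $U_{11}+U_{12}\ge2Gg^2\ge g^2/6$. The interaction at $x$ equals
\[
\frac{U_{11}+U_{12}}4n_x^2+\frac{U_{11}-U_{12}}4(n_{x1}-n_{x2})^2-\frac{U_{11}}2n_x\ge\frac{g^2}{24}n_x^2-gn_x .
\]
Together with the kinetic gap, this gives
\[
H_B^0-\cP\ge\frac{g^2n^2}{32|B|}-2gn\ge-\min\{32|B|,2gn\}\ge-2048\,\ell^3\min\{1,n/\nu\}.
\]
Thus $(S_\ell)$ holds if $g_0^{-\eps}\ge2048\,\ell_0^5$.

Let now $\ell>\ell_0$, and assume $(S_r)$ for all $r<\ell$. Apply \eqref{suba} with $r=\lfloor\ell/L\rfloor$, and note that $\cK_r\ge\cN_+/(4\ell^2)$. If $L$ is large, depending only on $\eps$, then
\begin{equation}\label{rough}
H_B^0\ge4\cP-C_L\nu^\eps\ell^{-2}.
\end{equation}
If $n>\nu^{1+6\eps}$, then $\cP\ge\nu^{6\eps}\ell^{-2}/100$, and $(S_\ell)$ follows. Otherwise, apply Lemma \ref{lims} to $X=H_B^0-2\cP$. On the range of $\zeta_2$ we have $\cP\ge M_0\ell^{-2-\eps}/200$, so $\zeta_2X\zeta_2\ge0$ by \eqref{rough}. On the range of $\zeta_1$ we use $2\cP\le\nu^{-1}\cW+\cT_2+k\ell^{-2}$, Proposition \ref{pbox} and \eqref{I}. They give
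\[
\ell^2X\ge c\min\{k^{5/2},\ell k^2\}-C(k+k^2\log\ell).
\]
Choose $\ell_0$ so large that $c\ell\ge C(1+\log\ell)$ for $\ell\ge\ell_0$. The right-hand side is then non-negative for $k\ge C'\log^2\ell$. For smaller $k$ it is at least $-C''(\log\ell)^5\min\{1,k\}$. Since $C''(\log\ell)^5\le\nu^\eps$, this proves $(S_\ell)$.

Finally, partitioning $\Z^3$ into $\ell$-boxes gives $H\ge-\nu^\eps g\ell^{-3}\cN$ at $\delta=0$. Let $\ell\to\infty$. \qed

\subsection{Proof of Proposition \ref{plow}}\label{s24}

Now $g$ is fixed, $\ell=\lceil\delta^{-1-\eps}\rceil$, $B=B_y$ and $\delta\to0$. Constants may depend on $g,R,\eta,\chi$. We work on a sector $\cN=n=\delta^2\ell^3\varrho\ge1$, and abbreviate
\[
F=\delta^5\ell^3\min\{e(\varrho),R\varrho\}\le R\delta^3n .
\]

\emph{Step 1: the gradient observable.} Let $\chi_y(x)=\chi((x-\delta^{-3/2}y)/\ell)$, and let $f_j(x)=\chi_y(x)-\chi_y(x-\mathrm e_j)$. These functions are supported in $B$, have mean zero, and are $O(\ell^{-1})$. Put
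\[
Y_j=\sum_xf_j(x)n_x,\qquad\Phi=\Phi_{R\delta^{3/2}}(Y,n).
\]
Since $\nabla\tilde\varrho=-\delta^{-7/2}\ell^{-3}(Y+O(\ell^{-2}n))$, we have
\[
\delta^5\ell^3\Phi_R(\nabla\tilde\varrho,\varrho)=\Phi+o(\delta^3)n,\qquad 0\le\Phi\le\min\{|Y|^2/4n,\ R\delta^{3/2}|Y|\}.
\]

Let $\hat f_j=\ell^{-3/2}f_j$ and $\mathcal S=\sum_jd\Gamma(|\hat f_j\rangle\langle\hat f_j|)$. Then $Y_j=O_j+O_j^*+O_j'$. Here $O_j$ moves a particle from the mode $\hat f_j$ to the zero mode, and $O_j'$ acts on nonzero modes, with $\|O_j'\psi\|\le C\ell^{-1}\|\cN_+\psi\|$. By Cauchy--Schwarz, $\sum_jO_j^*O_j\le n\mathcal S$, and also $[O_j,O_j^*]\le C\ell^{-2}n$. Hence
\begin{equation}\label{Y}
\av{\psi,|Y|^2\psi}^{1/2}\le2\sqrt n\,\av{\psi,\mathcal S\psi}^{1/2}+C\ell^{-1}\big(\sqrt n\|\psi\|+\|\cN_+\psi\|\big).
\end{equation}
The form $\sum_j|\av{\hat f_j,v}|^2$ is at most $\av{v,Dv}$, by summation by parts. It is also at most $C\ell^{-2}\|v\|^2$. Splitting $v$ at $D=J\ell^{-2}$ gives $\mathcal S\le(1+C/J)\cT_J$. Moreover $\mathcal S\le C\ell^{-2}\cN_+$. By \eqref{Y} and operator monotonicity of the square root,
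\begin{equation}\label{Phi}
\Phi\le C\delta^{3/2}\ell^{-1}\sqrt{n(\cN_++1)} .
\end{equation}

\emph{Step 2: dense boxes.} Use \eqref{suba} with $r=\lceil\delta^{-1+\eps}\rceil$, and $\pm(H_B-H_B^0)\le C\delta\cW$. Since $\delta\ll1/r$ and $\ell/r\le2\ell^{2\eps}$,
\begin{equation}\label{rough2}
H_B\ge4\cP+cr^{-3}n-C\ell^{3+\eps}r^{-5},\qquad \ell^{3+\eps}r^{-5}\le C\ell^{-2+11\eps}.
\end{equation}
If $n>\nu^{1+6\eps}$, the error term is $o(r^{-3}n)$. By \eqref{Phi}, $\Phi\le\cP+\ell^{-2}+C\ell^\eps\delta^3n$, and $\ell^{-2}+\ell^\eps\delta^3n=o(r^{-3}n)$. Thus $H_B\ge F+\Phi$, which suffices.

\emph{Step 3: the other boxes.} Let $n\le\nu^{1+6\eps}$, and apply Lemma \ref{lims} to $X=H_B-\cP$. On the range of $\zeta_2$, \eqref{rough2} gives $X\ge F+\cP$. On the range of $\zeta_1$, Proposition \ref{pbox} applies, and $gn/|B|\to0$ uniformly. By \eqref{I},
\[
X\ge(1-o(1))\cT_J+\delta^5\ell^3\big[e(\varrho)-o(1)(\varrho+\varrho^2+\varrho^{5/2})\big]\ge(1-o(1))\cT_J+F-o(\delta^3)n .
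\]
With $\Pi=\1_{\{\cN_+\le M_0/2\}}$ and $\Pi^\perp=1-\Pi$, we conclude that
\begin{equation}\label{comb}
H_B\ge F-o(\delta^3)n+(1-o(1))\Pi\cT_J+\tfrac1{100}\ell^{-2-\eps}\,\Pi^\perp\cN_+ .
\end{equation}
This proves the claim if $\varrho<\eta$. If $\varrho\ge\eta$, then $M_0^2\le n$ and $\ell^{-2}=o(\delta^3)n$. So \eqref{Y} and \eqref{Phi} give
\[
\Pi\Phi\Pi\le\Pi\big((1+C/J)\cT_J+o(\delta^3)n\big),\qquad \Pi^\perp\Phi\Pi^\perp\lessapprox M_0^{-1/2}\ell^{-2}\,\Pi^\perp\cN_+ .
\]
Since $\Phi\le(1+J^{-1})\Pi\Phi\Pi+(1+J)\Pi^\perp\Phi\Pi^\perp$, the claim follows from \eqref{comb} for large fixed $J$. \qed

\section{Boxes with few excitations}\label{s3}

This section proves Proposition \ref{pbox}, under its assumptions. The operator $\tilde H=H_B-\nu^{-1}\cW$ has couplings $\tU_{\sigma\tau}=U_{\sigma\tau}-2g/\nu$, and
\[
\tg_{\sigma\tau}:=\tU_{\sigma\tau}/(1+G\tU_{\sigma\tau})=g_{\sigma\tau}+O(g/\nu).
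\]
We call a mode \emph{low} if $0<\omega_p\le\Lambda^2\ell^{-2}$, and \emph{high} if $\omega_p>\Lambda^2\ell^{-2}$. Let $Q$ project onto the high modes. We denote by $l_{x\sigma}$ and $h_{x\sigma}$ the low and high parts of $a_{x\sigma}$, and use subscripts $L$ and $H$ for the corresponding parts of $\cN$ and $\cK$. Put
\[
\cW_H=g\sum|h_{x\sigma}h_{x\tau}|^2,\qquad \tilde H_H=\cK_H+\frac12\sum\tU_{\sigma\tau}|h_{x\sigma}h_{x\tau}|^2 .
\]

\subsection{High momenta}

The following lemma replaces positivity of the potential. It is the only place in this section where the induction hypothesis is used.

\begin{lemma}\label{lhigh}
On $\{\cN_H\le M\}$,
\[
\cR:=\Lambda^2\cN_H+\ell^2(\cN_H+1)^{-2/3}\cW_H\lessapprox\ell^2\tilde H_H .
\]
\end{lemma}

\begin{proof}
Consider states of $j\le M$ particles, all in high modes, with $j\ge1$. On these, $\tilde H_H$ and $\cW_H$ agree with $\tilde H$ and $\cW$ as forms. Apply \eqref{subb} with $r=\lceil gj^{2/3}\nu^{3\eps}\rceil$. Either $r=1$ or $r\le\ell/\Lambda$. In both cases $r<\ell$ and $\cK_r\ge c\Lambda^2\ell^{-2}j$.

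Let $S\subset B$ with $|S|\le Cjr^3$, and let $f$ have mean zero. Split $f$ at $D=j^{-2/3}r^{-2}$, and use \eqref{sob} for the lower part. This gives
\[
\|\1_Sf\|^2\le Cj^{2/3}r^2\av{f,\min\{D,r^{-2}\}f}.
\]
Apply this to each particle with the others frozen, taking for $S$ their $4r$-neighborhood. We obtain
\[
\nu^\eps gr^{-3}\mathcal Z_r\le C\nu^\eps gr^{-1}j^{2/3}\cK_r\le C\nu^{-2\eps}\cK_r ,
\]
and therefore $H_B^0\ge c\nu^{-\eps}\cK_r+g\cW/(100r)$.

If $r\ge2$, then $g/r\ge\frac12j^{-2/3}\nu^{-3\eps}$. If $r=1$, then $gj\le j^{1/3}$, and \eqref{sob} gives $\cW\le Cgj\cK\le Cj^{1/3}\cK_1$. In both cases, $\Lambda^2\ell^{-2}j+j^{-2/3}\cW\lessapprox H_B^0$. Finally, $\pm(\tilde H-H_B^0)\le C\nu^{-1+2\eps}\cW$, and this is absorbed because $j^{2/3}\le\nu^{0.28}$.
\end{proof}

Scattering into the high modes is described by the following matrices on $\ell^2(B)$:
\[
\sfG(x,y)=\int_0^\infty(Qe^{-\theta D})(x,y)^2\,d\theta,\qquad t_{\sigma\tau}=\tU_{\sigma\tau}(1+\tU_{\sigma\tau}\sfG)^{-1}.
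\]
Thus $\sfG$ is the kernel of $(Q\otimes Q)(D\otimes1+1\otimes D)^{-1}$ between the points $(x,x)$ and $(y,y)$. In particular, it is positive semi-definite. Let $v_{\sigma\tau}=t_{\sigma\tau}1$. The next lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{lscat}
Omitting the indices $\sigma\tau$, we have $\|t\|_{\ell^q\to\ell^q}\le Cg$ for $1\le q\le\infty$, and
\begin{gather}
\|v-\tg\|_1\le Cg\ell^3\Lambda/\nu,\qquad \|v-\tg\|_2^2\le Cg^2\ell^3/\nu,\label{v}\\
\sum_xv(x)=\tg|B|+\tg^2\sum_{p\text{ low}}\frac1{2\omega_p}+O(g^2\ell^2\log\ell).\label{vsum}
\end{gather}
If $f$ is in the span of the low modes, then $\|(t-\tg)f\|_2\le g\nu^{-1/50}\|f\|_2$.
\end{lemma}

\subsection{Quadratic transformation on high momenta}

Let $\tilde H(z)$ be obtained from $\tilde H$, in normal order, by replacing the two zero-mode annihilation operators by $z=(z_1,z_2)\in\C^2$. After a gauge transformation we may assume $z_\sigma\ge0$. Put
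\[
\phi_\sigma=z_\sigma|B|^{-1/2},\qquad\rho=\phi_1^2+\phi_2^2,\qquad\lambda=g\rho,\qquad\kappa=\ell^2\lambda .
\]
Until \eqref{fixedz} we assume $|z|^2\le\nu^{1+7\eps}$, so that $\kappa\lessapprox1$.

Let $\sfV$ be multiplication by the symmetric $2\times2$ matrix $\phi_\sigma\phi_\tau v_{\sigma\tau}(x)$. On $\ell^2(B;\C^2)$ define
\[
\sfs=-\int_0^\infty Qe^{-\theta D}\,\sfV\,e^{-\theta D}Q\,d\theta,\qquad\sfc=\sqrt{1+\sfs^2}.
\]
Then $D\sfs+\sfs D=-Q\sfV Q$ and $\|\sfV\|\le C\lambda$. From \eqref{heat} and $\|De^{-\theta D}\|\le\min\{12,1/\theta\}$, we find
\begin{equation}\label{s}
\|\sfs\delta_{x\sigma}\|^2\le\frac{C\kappa^2}{\Lambda\ell^3},\qquad\|\sfs\|_{\rm HS}^2\le\frac{C\kappa^2}{\Lambda}\le1,\qquad\ell^2\|D\sfs\|\le C\kappa\log\ell .
\end{equation}
Let $T$ be the Bogoliubov transformation of the high modes with
\[
T^*h_{x\sigma}T=h_{x\sigma}+\hat h_{x\sigma},\qquad\hat h_{x\sigma}=a((\sfc-1)\delta_{x\sigma})+a^*(\sfs\delta_{x\sigma}).
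\]
In particular,
\begin{equation}\label{hh}
\sum_{x,\sigma}\big(|\hat h_{x\sigma}|^2+|\hat h_{x\sigma}^*|^2\big)\le C(\cN_H+\kappa^2/\Lambda).
\end{equation}

Transforming $a_{x\sigma}a_{x\tau}$ produces a sum $A_0+A_1+A_2+A_H+F_1+F_2+F_3$ of families indexed by $(x,\sigma,\tau)$. With $x$ suppressed, they are
\begin{gather*}
A_0=\phi_\sigma\phi_\tau+\sfs(x\sigma,x\tau),\qquad A_1=\phi_\sigma l_\tau+\phi_\tau l_\sigma,\qquad A_2=l_\sigma l_\tau,\qquad A_H=h_\sigma h_\tau,\\
F_1=\phi_\sigma(h+\hat h)_\tau+\phi_\tau(h+\hat h)_\sigma,\qquad F_2=l_\sigma h_\tau+l_\tau h_\sigma,\\
F_3=\hat h_\sigma(l+h)_\tau+\hat h_\tau(l+h)_\sigma+\hat h_\sigma\hat h_\tau .
\end{gather*}
Since $\sfs(x\sigma,x\tau)=-\phi_\sigma\phi_\tau(\sfG v_{\sigma\tau})(x)$, we have $\tU A_0=\sfV$. For two such families, $X^*\tU Y$ and $X^*tY$ denote the expressions summed over all indices.

Fix a normalized vector $\xi$ with $\cN_+\le M$, and let $\av\cdot$ be the expectation in $\xi$. Set
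\[
\cQ=\kappa+\cN_L+\Lambda^{-1}\ell^2\cK_L+\cR .
\]
An operator $X$ is called \emph{negligible} if $\ell^2|\av X|\lessapprox\nu^{-1/100}\av\cQ$, uniformly in $\xi$. We also write $\nrm X^2=g\ell^2\sum\|X_{x\sigma\tau}\xi\|^2$, so that $\ell^2|\av{X^*\tU Y}|\le C\nrm X\,\nrm Y$.

\begin{lemma}\label{lquad}
Up to a negligible operator, $T^*\tilde H(z)T$ equals
\[
\mathsf E_z+\cK_L+\mathcal V_2+\tilde H_H+\cC+\cC^*+\tfrac12A_1^*\tU A_1 ,
\]
where $\cC=\frac12A_H^*\tU A_1$ and
\[
\mathsf E_z=\frac12\sum_{x,\sigma,\tau}\phi_\sigma^2\phi_\tau^2v_{\sigma\tau}(x),\qquad
\mathcal V_2=\frac12\sum_{x,\sigma,\tau}\tg_{\sigma\tau}\phi_\sigma\phi_\tau(l_{x\sigma}l_{x\tau}+\text{h.c.}).
\]
\end{lemma}

\begin{proof}
\emph{Kinetic energy.} The operator $T^*\cK_HT$ consists of $d\Gamma(\sfc D\sfc+\sfs D\sfs)$, a pair term with kernel $\sfc D\sfs+\sfs D\sfc$, and the constant $\tr\sfs D\sfs$. On the high modes, \eqref{s} gives
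\[
\ell^2\|\sfc D\sfc+\sfs D\sfs-D\|\lessapprox\kappa,\qquad\ell^2\|(\sfc-1)D\sfs\|_{\rm HS}\lessapprox\kappa .
\]
The resulting errors, multiplied by $\ell^2$, are $\lessapprox\av{\cN_H}+\kappa\av{\cN_H}^{1/2}\lessapprox\Lambda^{-1}\av\cQ$. So, up to a negligible operator,
\[
T^*\cK_HT=\cK_H-\tfrac12(A_H^*\tU A_0+\text{h.c.})-\tfrac12\tr\sfs\sfV .
\]
The middle term cancels the corresponding term of the interaction. The constant combines with $\frac12A_0^*\tU A_0$ to give $\mathsf E_z$.

\emph{Small terms.} Let $F=A_2+F_1+F_2+F_3$ and $W=(\cN_H+3)^{1/3}$. We claim that
\begin{equation}\label{F}
\nrm{WF}^2\lessapprox\nu^{-1/50}\av\cQ .
\end{equation}
By \eqref{sob},
\begin{equation}\label{l}
|l_{x\sigma}|^2\le C\Lambda\ell^{-1}\cK_L,\qquad\text{and}\qquad \ell^2\cK_L\le\Lambda^2M\ \text{ on }\{\cN_+\le M\}.
\end{equation}
Every summand of $F$ changes $\cN_H$ by at most two. With \eqref{s}, \eqref{hh} and \eqref{l}, we obtain
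\begin{align*}
\nrm{WF_1}^2&\le C\kappa\av{M^{2/3}\cN_H+\kappa^2/\Lambda}&&\lessapprox(M^{2/3}\Lambda^{-2}+\Lambda^{-1})\av\cQ,\\
\nrm{WF_2}^2&\le C\Lambda^3M^{5/3}\nu^{-1}\av{\cN_H}&&\lessapprox\Lambda M^{5/3}\nu^{-1}\av\cQ,\\
\nrm{WF_3}^2&\le C\kappa^2\Lambda^{-1}M^{5/3}\nu^{-1}\av{\cN_++\kappa^2}&&\lessapprox M^{5/3}\nu^{-1}\av\cQ,\\
\nrm{WA_2}^2&\le C\Lambda M\nu^{-1}\av{(1+\cN_H^{2/3})\ell^2\cK_L}&&\lessapprox(\Lambda^2M+\Lambda^{4/3}M^{5/3})\nu^{-1}\av\cQ .
\end{align*}
In the last line we used, with $K=\ell^2\cK_L\le\Lambda^2M$,
\[
\cN_H^{2/3}K=\Lambda^{-1}K^{2/3}(\Lambda^2\cN_H)^{2/3}(K/\Lambda)^{1/3}\le\Lambda^{1/3}M^{2/3}\cQ .
\]
The largest prefactor is $\Lambda^{4/3}M^{5/3}\nu^{-1}=\nu^{-7/300}$, so \eqref{F} holds. We also have
\[
\nrm{W^{-1}A_H}^2\le\av\cR,\qquad\nrm{A_1}^2\le C\kappa\av{\cN_L}.
\]
Hence $F^*\tU F$, $A_H^*\tU F$ and $A_1^*\tU F$ are negligible.

\emph{Terms containing $A_0$.} It remains to consider $A_0^*\tU(A_1+F)$. Write $A_0=A_0'+A_0''$, where $\tU A_0'=\phi_\sigma\phi_\tau\tg_{\sigma\tau}$ does not depend on $x$. The products of $A_0'$ with $A_1$, $F_1$ and $F_2$ vanish, by orthogonality of the modes. The product with $A_2$ gives $\mathcal V_2$. By \eqref{hh},
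\[
\ell^2|\av{A_0'^*\tU F_3}|\le C\kappa\av{\cN_H+\kappa^2/\Lambda}^{1/2}\av{\cN_++\kappa^2/\Lambda}^{1/2}\lessapprox\Lambda^{-1/2}\av\cQ .
\]
By \eqref{v}, $\nrm{A_0''}\le C\kappa$, so $A_0''^*\tU F$ is negligible. Finally, by \eqref{v} and \eqref{l},
\[
\ell^2|\av{A_0''^*\tU A_1}|\le C\ell^2\rho^{3/2}\max\|v-\tg\|_1\max\|l_{x\sigma}\xi\|\le C\kappa^{3/2}\Lambda^2\nu^{-1/2}\av\cQ^{1/2}.
\]
This is negligible, since $\Lambda^2\nu^{-1/2}=\nu^{-0.06}$.
\end{proof}

\subsection{The cubic transformation}

\begin{lemma}\label{lcub}
Let $\vartheta=\nu^{-1/200}$. On $\{\cN_+\le M\}$, up to a negligible operator,
\[
(1-\vartheta)\tilde H_H+\cC+\cC^*+\tfrac12A_1^*\tU A_1\ge\tfrac12A_1^*\tg A_1-C\vartheta\lambda\cN_L .
\]
\end{lemma}

\begin{proof}
Introduce the exclusion cutoff $\Theta=\1_{\{\cN_H=0\}}$. Since
\[
\nrm{WA_1(1-\Theta)}^2\le C\kappa M\av{\cN_H}\lessapprox M\Lambda^{-2}\av\cR=\nu^{-0.03}\av\cR ,
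\]
the operator $\cC(1-\Theta)$ is negligible. The operator $\cC\Theta$ maps into the sector $\cN_H=2$, where $\tilde H_H$ is invertible by Lemma \ref{lhigh}. Define
\[
\cB^\sharp=(1-\vartheta)^{-1}\tilde H_H^{-1}\cC\Theta .
\]
It creates a high pair only if no high particle is present. Therefore $(\cB^\sharp)^2=0$ and $e^{\cB^\sharp}=1+\cB^\sharp$, and we have the exact identity
\[
(1-\vartheta)(e^{\cB^\sharp})^*\tilde H_He^{\cB^\sharp}=(1-\vartheta)\tilde H_H+\cC\Theta+\Theta\cC^*+(1-\vartheta)^{-1}\Theta\cC^*\tilde H_H^{-1}\cC\Theta .
\]
The left-hand side is non-negative on $\{\cN_H\le M\}$, by Lemma \ref{lhigh}.

On the sector with two high particles, let $\iota$ be the restriction of a wave function to coinciding positions. There $A_H=\sqrt2\,\iota$ and $\tilde H_H=D\otimes1+1\otimes D+\iota^*\tU\iota$. The resolvent identity gives $\iota\tilde H_H^{-1}\iota^*=\sfG(1+\tU\sfG)^{-1}$ on families symmetric in $\sigma,\tau$. Since $\tU^2\sfG(1+\tU\sfG)^{-1}=\tU-t\ge0$, we get
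\[
\Theta\cC^*\tilde H_H^{-1}\cC\Theta=\tfrac12\Theta A_1^*(\tU-t)A_1\le\tfrac12A_1^*(\tU-t)A_1\le C\lambda\cN_L .
\]
This proves the claim with $t$ in place of $\tg$. By the last statement of Lemma \ref{lscat}, $A_1^*(t-\tg)A_1$ is negligible.
\end{proof}

\subsection{Proof of Proposition \ref{pbox}}

By \eqref{hh},
\[
T^*\cT_JT\le\cT_{J,L}+CJ\ell^{-2}(\cN_H+\kappa^2/\Lambda),
\]
where $\cT_{J,L}$ is the low part of $\cT_J$. The error here is negligible. Combine Lemmas \ref{lquad} and \ref{lcub}. By Lemma \ref{lhigh}, the unused term $\vartheta\tilde H_H$ absorbs the contribution of $\cR$ to all negligible errors.

In $\mathcal V_2$ and $A_1^*\tg A_1$ we may replace $\tg_{\sigma\tau}$ by $(-1)^{\sigma+\tau}g$. Indeed, the difference of the couplings is $\lessapprox g/\nu$, and there are $O(\Lambda^3)$ low modes, so the change is negligible. For $\rho>0$, let $b_p=\rho^{-1/2}(\phi_1a_{p1}-\phi_2a_{p2})$, where $a_{p\sigma}$ annihilates the mode $p$. The sum $\mathcal V_2+\frac12A_1^*\tg A_1$ then becomes
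\[
\lambda\sum_{p\text{ low}}\Big(b_p^*b_p+\frac12(b_p^2+b_p^{*2})\Big)+g(\phi_1^2-\phi_2^2)(\cN_{L,1}-\cN_{L,2}).
\]
By \eqref{vsum},
\[
\mathsf E_z\ge\frac{g|B|}2(\phi_1^2-\phi_2^2)^2-\frac{g\delta}4|B|\rho^2+\sum_{p\text{ low}}\frac{\lambda^2}{4\omega_p}-C\ell^{-2}\kappa^2\log\ell .
\]
The two terms containing $\phi_1^2-\phi_2^2$ add up to at least $-gM\cN_L/(2|B|)$, which is negligible.

After paying for the remaining errors, the low modes have the dispersion
\[
\omega_p'=(1-\Lambda^{-1})\omega_p-\nu^{-1/300}\ell^{-2}-(1-J^{-1})\min\{\omega_p,J\ell^{-2}\}\ge\frac{\omega_p}{2J},
\]
and there is an additive error of at most $\kappa\ell^{-2}$. For each mode,
\[
\omega_p'b_p^*b_p+\lambda\Big(b_p^*b_p+\frac12(b_p^2+b_p^{*2})\Big)\ge\beta(\omega_p',\lambda)-\frac{\lambda^2}{4\omega_p'}\ge\beta(\omega_p,\lambda)-\frac{\lambda^2}{4\omega_p'} .
\]
The mode counting bound gives
\[
\sum_{p\text{ low}}\Big(\frac1{\omega_p'}-\frac1{\omega_p}\Big)\le C_J\ell^2,\qquad\sum_{p\text{ high}}\beta(\omega_p,\lambda)\le C\kappa^3\Lambda^{-1}\ell^{-2}\le\kappa\ell^{-2}.
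\]
Since $\beta(\omega(p),\lambda)$ decreases in each $p_j\in[0,\pi]$, we also have $\sum_{p\ne0}\beta(\omega_p,\lambda)\ge|B|I(\lambda)-C\lambda^2\ell^2$. Altogether, $T^*(\tilde H(z)-\cT_J)T\ge\mathsf F(z)$ on $\{\cN_+\le M\}$, where
\[
\mathsf F(z)=-\frac{g\delta|z|^4}{4|B|}+|B|I(\lambda)-C_J\ell^{-2}(\kappa+\kappa^2\log\ell).
\]

Since $\|\sfs\|_{\rm HS}\le1$, we have the standard bound $T(\cN_++1)^jT^*\le C_j(\cN_++1)^j$ for every $j$. Thus, if a normalized vector has $\cN_+\le M_0$, its image under $T^*$ has a component in $\{\cN_+>M\}$ that is smaller than any power of $\nu$, also when weighted by $\cN_+^2$. All operators involved are bounded by $\nu^C(\cN_++1)^2$. Therefore
\begin{equation}\label{fixedz}
\tilde H(z)-\cT_J\ge\mathsf F(z)-\nu^{-10}\qquad\text{on }\{\cN_+\le M_0\}.
\end{equation}

Finally, let $\psi$ be normalized, with $\cN=n\ge1$ and $\cN_+\le M_0$. Let $\psi_z$ be its partial scalar product with the coherent state $|z\rangle$ of the two zero modes. Then $d\mu(z)=\|\psi_z\|^2dz/\pi^2$ is a probability measure with
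\[
\int|z|^2d\mu\ge n-M_0,\qquad\int|z|^{2j}d\mu\le(n+j+1)^j .
\]
The upper symbol of $\tilde H$ differs from $\tilde H(z)$ by at most $Cg(|z|^2+\cN_++1)/|B|$, as in \cite{LSY}. This costs $Ck\ell^{-2}$. By Markov's inequality with large $j$, the region $|z|^2>\nu^{1+7\eps}$ contributes $O(\nu^{-10})$ to all integrals, and $\nu^{-10}\le k\ell^{-2}$. Integrate \eqref{fixedz}, and use
\[
\int|B|I(\lambda)\,d\mu\ge|B|I\Big(\frac{g(n-M_0)_+}{|B|}\Big)\ge|B|I\Big(\frac{gn}{|B|}\Big)-Ck^{3/2}\frac{M_0}{\nu}\ell^{-2}.
\]
Here we used Jensen's inequality and $I'(\lambda)\le C\lambda^{3/2}$. Since $k^{1/2}M_0\le\nu$, the proposition follows. \qed

\section{The trial state}\label{s4}

This section proves Proposition \ref{pup}. Now $D=-\Delta$ on $\Z^3$, and $\|\nabla f\|^2=\av{f,Df}$. Put
\[
\phi(x)=\delta u(\delta^{3/2}x),\qquad\lambda=g\phi^2 .
\]
The support of $\phi$ has $O(\delta^{-9/2})$ sites, so an error $o(\delta^5)$ per site is admissible. Constants may depend on $g$, on $u$, and on the fixed parameters $\theta$ and $w$ below.

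With $d=(a_1+a_2)/\sqrt2$ and $b=(a_1-a_2)/\sqrt2$, the interaction at each site is
\begin{equation}\label{db}
\frac{U_{11}}4|d^2+b^2|^2+\frac{U_{12}}4|d^2-b^2|^2+U_{11}|db|^2 .
\end{equation}

\subsection{Quadratic transformation}

Fix $\theta>0$, and let $D'=D+\theta\delta^2$ and $\sfR=(D')^{-1}$. The kernel $\sfR(x-y)$ is non-negative, and by Fourier transformation
\begin{equation}\label{R}
\|\sfR\|_1\le C\delta^{-2},\qquad\|\sfR\|_2\le C\delta^{-1/2},\qquad\||x|\sfR\|_2\le C\delta^{-3/2}.
\end{equation}
Moreover, $0\le2G-\sfR(0)\le C_0\sqrt\theta\,\delta$ with an absolute constant $C_0$. The finite matrix $A=g\phi\sfR\phi$ satisfies $0\le A\le C$. Define
\[
\gamma=\frac12\Big(\frac{1+A}{\sqrt{1+2A}}-1\Big),\qquad\alpha=-\frac A{2\sqrt{1+2A}} .
\]
Since $\alpha^2=\gamma(1+\gamma)$, there is a pure quasi-free state $\psi_b$ of the $b$-particles, supported in $\operatorname{supp}\phi$, with $\av{b_x^*b_y}=\gamma(x,y)$ and $\av{b_xb_y}=\alpha(x,y)$. We have $\gamma=O(A^2)$ and $\alpha=-A/2+O(A^2)$, and $A^2(x,x)\le C\delta^3$ by \eqref{R}. Hence
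\begin{equation}\label{ga}
\gamma(x,y)=O(\delta^3),\qquad\alpha(x,y)=O(\delta^2),\qquad\alpha(x,x)=-G\lambda(x)+O(\delta^3).
\end{equation}

\begin{lemma}\label{lsc}
With $C_1$ independent of $\theta$,
\[
\tr D\gamma+\tr\lambda(\gamma+\alpha)+\frac G2\sum_x\lambda(x)^2\le\sum_xI(\lambda(x))+\big(C_1\sqrt\theta+o(1)\big)\delta^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $\gamma=A^2q(A)$, with $q\ge0$ bounded. The IMS formula gives $g\phi D'\phi=\frac12(\lambda D'+D'\lambda)+\mathsf E$, with $\|\mathsf E\|\le C\delta^5$. Therefore
\[
AD'A=\tfrac12(A\lambda+\lambda A)+g\phi\sfR\mathsf E\sfR\phi .
\]
By \eqref{R}, the last term has trace norm $O(\delta^6)$ per site. So, up to this error, $\tr D\gamma\le\tr D'\gamma=\tr\lambda Aq(A)$. The first two terms in the lemma are thus bounded by $\tr\lambda F(A)$, where
\[
F(t)=\frac{\sqrt{1+2t}-1-t}{2t}=-\frac t4+t^2F_2(t)
\]
and $F_2$ is continuous. We claim that, uniformly in $x$ and with $\omega'=\omega+\theta\delta^2$,
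\begin{equation}\label{sz}
F(A)(x,x)=\int F\Big(\frac{\lambda(x)}{\omega'(p)}\Big)\frac{dp}{(2\pi)^3}+o(\delta^3).
\end{equation}
For the linear term this is exact. For $A^j$ with $j\ge2$, write out the kernel and replace each $\lambda(x')$ by $\lambda(x)$. Since $|\lambda(x')-\lambda(x)|\le C\delta^{7/2}|x'-x|$, the error is at most
\[
C_j\delta^{2j+3/2}\||x|\sfR\|_2\|\sfR\|_2\|\sfR\|_1^{j-2}\le C_j\delta^{7/2}.
\]
Approximating $F_2$ uniformly by polynomials proves \eqref{sz}, because $t^2$ contributes $O(\delta^3)$ to either side. Finally,
\[
\lambda F(\lambda/\omega')=\beta(\omega',\lambda)-\frac{\lambda^2}{4\omega'}\le\beta(\omega,\lambda)-\frac{\lambda^2}{4\omega'},
\]
and the bound on $2G-\sfR(0)$ concludes the proof.
\end{proof}

\subsection{The cubic transformation and proof of Proposition \ref{pup}}

Let $w$ be a real, finitely supported function. The inequality $w(0)^2\le2G\|\nabla w\|^2$ is sharp, and so
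\begin{equation}\label{var}
\inf_w\big[2\|\nabla w\|^2+U_{11}(1-w(0))^2\big]=\frac{U_{11}}{1+GU_{11}}=g .
\end{equation}
Put $f_x(y)=-\phi(y)w(y-x)$ and $n^b_x=b_x^*b_x$. We define commuting unitaries $T_x$ and the trial state $\Psi$ by
\[
T_x=\exp\big(n^b_x(d^*(f_x)-d(f_x))\big),\qquad\Psi=e^{d^*(\phi)-d(\phi)}\prod_xT_x\,(\Omega_d\otimes\psi_b),
\]
where $\Omega_d$ is the vacuum of the $d$-particles. Given the occupation numbers $n^b$, the $d$-particles are in the coherent state with amplitude $Z=\phi+\sum_xn_x^bf_x$. Two coherent states with real amplitudes $Z,Z'$ have overlap $e^{-\|Z-Z'\|^2/2}$. Every expectation in $\Psi$ that we need thus reduces to that of a polynomial in $\psi_b$, denoted $\av\cdot_b$. By \eqref{ga} and Wick's rule, normal-ordered monomials of degree at least four have $\av\cdot_b=O(\delta^4)$. Write $\gamma_x=\gamma(x,x)$ and $\alpha_x=\alpha(x,x)$. The following formulas hold up to $O(\delta^6)$ per site.

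Using $D\phi=O(\delta^4)$, the kinetic energy of the $d$-particles is
\[
\av{\|\nabla Z\|^2}_b=\|\nabla\phi\|^2+\|\nabla w\|^2\sum_x\phi(x)^2\gamma_x .
\]
Next, $\av{\Psi,b_x^*b_y\Psi}=\gamma(x,y)e^{-\|f_x-f_y\|^2/2}$, and $|\gamma(x,y)|\le(\gamma_x+\gamma_y)/2$. Hence the kinetic energy of the $b$-particles is at most
\[
\tr D\gamma+\frac12\sum_x\gamma_x\sum_{|y-x|=1}\|f_x-f_y\|^2=\tr D\gamma+\|\nabla w\|^2\sum_x\phi(x)^2\gamma_x .
\]
The last term of \eqref{db} gives
\[
U_{11}\av{Z(x)^2n_x^b}_b=U_{11}(1-w(0))^2\phi(x)^2\gamma_x .
\]
By \eqref{var}, a suitable choice of $w$ makes the three terms containing $\phi^2\gamma_x$ add up to at most $\tr\lambda\gamma+\eta\delta^{1/2}/4$.

For the first two terms of \eqref{db}, we have in the state $\Psi$
\[
\av{|d_x^2|^2}=\phi(x)^4,\qquad\av{|b_x^2|^2}=\alpha_x^2,\qquad\av{d_x^{*2}b_x^2}=e^{-2\|f_x\|^2}\av{Z(x)^2b_x^2}_b=\phi(x)^2\alpha_x .
\]
Insert $\alpha_x=-Gg\phi^2+O(\delta^3)$, together with
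\[
U_{11}(1-Gg)=g,\qquad U_{12}(1+Gg)^2=-g(1+Gg)-g\delta+O(\delta^2).
\]
This yields
\[
\frac{U_{11}}4(\phi^2+\alpha_x)^2+\frac{U_{12}}4(\phi^2-\alpha_x)^2=-\frac{g\delta}4\phi^4+\frac G2\lambda^2+\lambda\alpha_x+O(\delta^6).
\]
Summing all contributions and using Lemma \ref{lsc}, we find
\[
\av{\Psi,H\Psi}\le\|\nabla\phi\|^2+\sum_x\Big[-\frac{g\delta}4\phi^4+I(g\phi^2)\Big]+\Big(C_1\sqrt\theta+\frac\eta4+o(1)\Big)\delta^{1/2}.
\]
By \eqref{I} and convergence of Riemann sums, this is the required energy bound if $\theta$ is chosen small.

It remains to count the particles. The expected number of $b$-particles is $\tr\gamma=O(\delta^{-3/2})$. Given $n^b$, the number of $d$-particles is Poisson with mean $\|Z\|^2$. Moreover, $\av{\|Z-\phi\|^2}_b=O(\delta^{1/2})$ and $\delta^{5/2}\|\phi\|^2\to\int u^2$. Hence $\av{|\delta^{5/2}\cN-\int u^2|}\to0$. \qed

\appendix

\section{Proof of Lemma \ref{lscat}}\label{appA}

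The symmetric matrix $\sfG$ has non-negative entries, with row sums
\[
G_B(x)=\frac12\int_0^\infty(Qe^{-\theta D})(x,x)\,d\theta\le C .
\]
It is therefore bounded on every $\ell^q$, and a Neumann series gives $\|t\|\le Cg$. Let $\mathrm d(x)\ge1$ be the distance from $x$ to $\Z^3\setminus B$. We claim that
\begin{equation}\label{GB}
G_B(x)-G=-\frac12\int_0^\infty(P_Le^{-\theta D})(x,x)\,d\theta+O(1/\mathrm d(x)),
\end{equation}
where $P_L$ projects onto the low modes.

By \eqref{heat}, the nonzero modes contribute $O(1/\ell)$ for $\theta\ge\ell^2$, and the same holds for the heat kernel $\mathsf p_\theta$ of $\Z^3$. The zero mode contributes $O(1/\ell)$ for $\theta\le\ell^2$. By reflection, $e^{-\theta D}(x,x)-\mathsf p_\theta(0)$ is the sum of $\mathsf p_\theta(x-x')$ over the mirror images $x'\ne x$. These lie at distance at least $\mathrm d(x)$ from $x$, and there is one in each reflected copy of $B$. The standard bound $\int_0^{\ell^2}\mathsf p_\theta(y)\,d\theta\le C|y|^{-1}e^{-c|y|/\ell}$ now proves \eqref{GB}.

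The first term on the right of \eqref{GB} is $O(\Lambda/\ell)$. Hence
\[
\|G_B-G\|_1\le C\ell^2\Lambda,\qquad\|G_B-G\|_2^2\le C(\ell^2+\Lambda^2\ell),
\]
\[
\sum_x(G_B(x)-G)=-\sum_{p\text{ low}}\frac1{2\omega_p}+O(\ell^2\log\ell).
\]
Since $t^{-1}-\tg^{-1}=\sfG-G$, we have
\begin{equation}\label{res}
t-\tg=-\tg\,t(\sfG-G).
\end{equation}
Applying \eqref{res} to the constant function gives \eqref{v}. It also gives
\[
\sum_xv(x)=\tg|B|-\tg^2\sum_x(G_B(x)-G)-\tg\av{v-\tg,G_B-G}.
\]
The last term is $O(g^3(\ell^2+\Lambda^2\ell))=O(g^2\ell^2)$, which proves \eqref{vsum}.

Finally, let $f=P_Lf$ with $\|f\|_2=1$, and put $q=\Lambda/\ell$. Then
\[
\|(G_B-G)f\|_2\le\|f\|_\infty\|G_B-G\|_2\le C\Lambda^{3/2}(\ell^{-1/2}+q).
\]
By Cauchy--Schwarz, regarding $f$ as a multiplication operator in the last expression,
\[
\|(\sfG-G_B)f\|_2^2\le C\sum_{x,y}\sfG(x,y)|f(x)-f(y)|^2=C\int_0^\infty\|[f,Qe^{-\theta D}]\|_{\rm HS}^2\,d\theta .
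\]
By \eqref{heat}, the integrand is at most $C\theta^{-3/2}$. It is also at most $C(q^3+\theta^2q^2)$. Indeed, $(1-Q)(x,x)\le Cq^3$, and
\[
\|[f,e^{-\theta D}]\|_{\rm HS}\le\theta\|[f,D]\|_{\rm HS}\le C\theta q .
\]
If $q\le1$, splitting the integral at $\theta=q^{-1/2}$ gives $\|(\sfG-G_B)f\|_2\le Cq^{1/8}$. If $q>1$, this bound is trivial. By \eqref{res},
\[
\|(t-\tg)f\|_2\le Cg\big((\Lambda/\nu)^{1/8}+\Lambda^{3/2}\nu^{-1/2}+\Lambda^{5/2}\nu^{-1}\big)\le g\nu^{-1/50}.
\]
\hfill$\square$

\section{Proof of Lemma \ref{lcl}}\label{appB}

Let $\mathsf K=\int\1_{\{\varrho\ge\eta\}}\Phi_R(\nabla\tilde\varrho,\varrho)$ and $\varrho'=(\tilde\varrho-\eta)_+$. Then $\int\Phi_R(\nabla\varrho',\varrho)\le\mathsf K$. Testing with unit vectors $X$ gives $\|\nabla\varrho'\|_1\le\mathsf K+m$. Moreover,
\begin{equation}\label{diff}
0\le\varrho-\varrho'\le(\varrho-\tilde\varrho)+\eta .
\end{equation}
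Let a bar denote convolution with $(8\pi)^{-1}R^3e^{-R|y|}$, so that $|\nabla\bar F|\le R\bar F$ for $F\ge0$. Put
\[
u=(\sqrt{\bar\varrho}-\eta^{1/4})_+,\qquad X=\1_{\{\bar\varrho>\sqrt\eta\}}\frac{\nabla\bar\varrho}{2\bar\varrho}.
\]
Then $\int u^2\le m$ and $|X|\le R/2$. Testing with $\bar X$ and using Jensen's inequality,
\[
\mathsf K\ge\int\big(X\cdot\nabla\overline{\varrho'}-|X|^2\bar\varrho\big)\ge\int|\nabla u|^2-R^2\int_{\{\bar\varrho>\sqrt\eta\}}\big(\bar\varrho-\overline{\varrho'}\big)\ge\int|\nabla u|^2-2R^2\sqrt\eta\,m .
\]
The last step uses \eqref{diff} and $|\{\bar\varrho>\sqrt\eta\}|\le m/\sqrt\eta$.

The function $e_-=\min\{e,0\}$ satisfies $|e_-(a)-e_-(b)|\le C\min\{1,a+b\}|a-b|$. In $\int e_-(\cdot)$, pass successively from $\varrho$ to $\varrho'$, $\overline{\varrho'}$, $\bar\varrho$ and $u^2$. By \eqref{diff}, the first and third steps cost $C\eta m$. The second costs $CR^{-1}\|\nabla\varrho'\|_1\le CR^{-1}(\mathsf K+m)$. The fourth costs $C\eta^{1/4}m$, because $0\le\bar\varrho-u^2\le2\eta^{1/4}\sqrt{\bar\varrho}$. Using also $e_-(u^2)\ge-Cu^2$, the expression in the lemma is at least
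\[
(1-\eta-CR^{-1})\int\big[|\nabla u|^2+e_-(u^2)\big]-C(R^{-1}+R^2\eta^{1/4})m .
\]
Truncating $u^2$ at the positive zero of $e$ shows that the integral is at least $\cE(m')$ for some $m'\le m$. Since $\cE$ is non-increasing and non-positive, the lemma follows. \hfill$\square$

\end{document}
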